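# Learning deep ReLU networks in fixed polynomial time by basis updates and Galerkin steps

Claude

*Autonomous unpublished manuscript*

**Abstract.** An algorithm is given that learns a ReLU network without biases, of any depth and with arbitrary weights, from its values at standard Gaussian points of $\mathbb R^d$. For a network with $S$ units and Lipschitz constant $\Lambda$, and for any $\beta\in(0,1]$, the $L^2$ error $\varepsilon\Lambda$ is reached with $Cd^{1+\beta}\varepsilon^{-2}$ samples and $Cd^{3+\beta}\varepsilon^{-2}$ operations, where $C$ depends only on $S$ and $\beta$. Earlier bounds either grow exponentially in $1/\varepsilon$ or have an exponent of $d$ that grows with $S$. The construction resembles the basis-update and Galerkin principle from the time integration of symmetric low-rank tensors. It has two corresponding properties: all linear pieces of non-negligible probability are recovered exactly, and the error bound does not depend on small singular values of the weight matrices.

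## 1 Introduction

This paper is concerned with learning an unknown feed-forward ReLU network $f:\mathbb R^d\to\mathbb R$ without biases from independent samples $(x,f(x))$, where $x$ is standard Gaussian. The network has $S$ units and Lipschitz constant $\Lambda$, and nothing is assumed about its weights. We construct an approximation with $\|\hat f-f\|_{L^2}\le\varepsilon\Lambda$ at a cost

$$
C(S)\cdot\operatorname{poly}(d,1/\varepsilon),\tag{1}
$$

where the degree of the polynomial is an absolute constant.

The question arises from two lines of work. Chen, Klivans and Meka [7] learn such networks in a time that is a fixed polynomial in $d$, multiplied by a factor that is exponential in a power of $1/\varepsilon$. Diakonikolas, Iakovidis, Kane and Ren [11] treat all homogeneous Lipschitz functions of few linear forms, again with exponential dependence on the accuracy. For one hidden layer, polynomial dependence on $1/\varepsilon$ was obtained in [6, 9, 12]. The best of these bounds is $(dS/\varepsilon)^{O(S)}$, due to Diakonikolas and Kane [12], and an exponent growing with $S$ is unavoidable for algorithms that use only correlational statistical queries [13]. To our knowledge, it has been open whether (1) can be achieved, even for one hidden layer.

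Our algorithm resembles the integrator of Ceruti and Lubich [5] for symmetric low-rank matrices and Tucker tensors. It solves a first problem only to obtain a basis, and then determines all remaining unknowns from a small problem in that basis. The analysis shows that the basis contains what the second substep needs, without requiring it to be close to an exact singular subspace. For this reason small singular values do no harm. Basis augmentation was added in [4], and versions of high order are given in [15].

A similar principle appears here on two levels. An inner iteration finds one linear piece of $f$. Each of its steps builds a basis of bounded size, and searches in its span for a direction that separates some pieces from others. On the outer level, the gradients of the pieces form the basis for a final Galerkin approximation. We will show that the pieces are found exactly, and that no condition number or separation of the weights enters the cost or the error.

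Several other ingredients have precedents. Growing a subspace from filtered second moments is the method of [7, 8]. Gaussian reweighting is used in [3, 18], and localization by Gaussian rejection sampling in [14]. The components of a mixture of linear regressions are found and removed one at a time in [16]; there the component is independent of $x$, whereas here it is determined by $x$. A union of $m$ hyperplanes can be recovered exactly by polynomial interpolation at cost $d^{O(m)}$ [20]. What is new here is the use of a trace identity that survives every Gaussian filter, so that steps of constant accuracy can be repeated without accumulation of errors.

The result concerns complexity, and the constant $C(S)$ is far too large for computations. Biases and noisy labels are not covered. The output is a piecewise linear function that need not be a network. We count operations on real numbers, including the exponential function and uniform random numbers, and charge $O(D^3)$ for a symmetric $D\times D$ eigendecomposition.

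Section 2 recalls the principle and collects standard inequalities. Section 3 presents and analyses the inner iteration. Section 4 gives the learning algorithm with its exactness property and error bound.

Matrices are written in boldface, $\mathbf P_V$ is the orthogonal projection onto $V$, and the matrix norm is the spectral norm. The letter $c$ stands for absolute constants, and $C$ for constants depending only on the parameters $m$ and $\beta$ introduced below.

## 2 Symmetric tensors and Gaussian measures: recap of the basis-update and Galerkin principle

Let $A$ be a symmetric tensor of order $k$ and $\mathbf P$ an orthogonal projection. A basis that is accurate in one mode is accurate in all modes:

$$
\|A-A\times_1\mathbf P\cdots\times_k\mathbf P\|^2\le k\,\|A-A\times_1\mathbf P\|^2 .
$$

This follows from the telescoping argument of [5, Section 5.3] and the orthogonality of its terms. In [5], a Galerkin step then turns such an estimate into a bound for the computed tensor.

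The Hermite coefficients of $f$ are symmetric tensors. Summing the inequality over them gives the Gaussian Poincaré inequality in the form known from active subspaces [10],

$$
\big\|f-\mathbb E[f\mid \mathbf Px]\big\|_{L^2}^2\le \mathbb E\,|(\mathbf I-\mathbf P)\nabla f|^2 .\tag{2}
$$

The right-hand side is at most $\Lambda^2\gamma$ if the range of $\mathbf P$ contains $\nabla f$ outside a set of probability $\gamma$. No singular value appears. Two obstacles remain: gradients are not observed, and approximating a general Lipschitz function of $\mathbf Px$ costs a power of $1/\varepsilon$ that grows with the rank. Section 3 removes the first obstacle, and a localized form of (2), Lemma 5, removes the second.

We use the following known facts.

* **(F1)** Linear images of log-concave measures are log-concave, and a log-concave real random variable satisfies $\mathbb EX^4\le c(\mathbb EX^2)^2$ [1].
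* **(F2)** A log-concave density on $\mathbb R^r$ with identity covariance is bounded by $2^{8r}r^{r/2}$ [17, Theorem 5.14].
* **(F3)** If a probability density on an open convex set is $e^{-|x|^2/2}$ times a log-concave function, then $\operatorname{Var}\varphi\le\mathbb E|\nabla\varphi|^2$ for locally Lipschitz $\varphi\in L^2$ [2].
* **(F4)** The empirical second-moment matrix $\hat{\mathbf G}$ of $n\ge D$ independent standard Gaussian vectors of dimension at most $D$ satisfies $\mathbb E\|\hat{\mathbf G}-\mathbf I\|^2\le cD/n$ [19, Theorem 4.6.1].

We also need an elementary consequence of homogeneity. Let $X$ be a standard Gaussian vector in $\mathbb R^n$ conditioned on a cone, and let $\varphi$ be positively homogeneous of degree one. The radius $R=|X|$ has the $\chi_n$ distribution and is independent of $X/R$. Since $\mathbb ER^3=(n+1)\mathbb ER$, we have $\operatorname{Cov}(\varphi(X),R^2)=\mathbb E\varphi(X)$. With $\operatorname{Var}R^2=2n$, the Cauchy–Schwarz inequality gives

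$$
\mathbb E\varphi(X)^2\le(2n+1)\operatorname{Var}\varphi(X).\tag{3}
$$

## 3 Conic mixtures: a basis-update and Galerkin iteration for one hyperplane

The points $(x,f(x))$ lie on finitely many hyperplanes of $\mathbb R^D$, where $D=d+1$. In this section we find one of them. We fix an integer $m\ge2$ and $\beta\in(0,1]$.

### 3.1 Conic mixtures and filters

A *conic mixture* is a probability measure $\nu=\sum_ip_i\nu_i$ on $\mathbb R^D$, with at most $m$ components and weights $p_i>0$, of the following form. There is a subspace $U$ with $\dim U\le m$. For each $i$ there are a unit *normal* $n_i\in U$ and a nonempty, relatively open convex cone $K_i\subset n_i^\perp$ with $K_i+U^\perp=K_i$. The component $\nu_i$ is the standard Gaussian measure of the hyperplane $n_i^\perp$, conditioned on $K_i$. We write $\boldsymbol\Sigma_i$ and $\boldsymbol\Sigma$ for the means of $\xi\xi^\top$ under $\nu_i$ and $\nu$.

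A *filter* is a $D\times D$ matrix $\mathbf T$ with $\mathbf T^\top\mathbf T\succeq\mathbf I$. It accepts a draw $\xi$ from $\nu$ with probability

$$
w_{\mathbf T}(\xi)=\exp\big(-\tfrac12(|\mathbf T\xi|^2-|\xi|^2)\big)
$$

and then outputs $\mathbf T\xi$. We denote the acceptance probability by $z_\nu(\mathbf T)=\mathbb E_\nu w_{\mathbf T}$ and the law of the output by $\nu^{\mathbf T}$. Applying $\mathbf T$ and then $\mathbf T'$ is the same as applying $\mathbf T'\mathbf T$.

**Lemma 1.** *Let $\nu$ be a conic mixture.*

*(a) $\nu^{\mathbf T}$ is a conic mixture with subspace $\mathbf T^{-\top}U$, normals parallel to $\mathbf T^{-\top}n_i$, and weights $p_iz_{\nu_i}(\mathbf T)/z_\nu(\mathbf T)$.*

*(b) The vector $\mathbf P_{U^\perp}\xi$ is standard Gaussian in $U^\perp$ and independent of the pair $(i,\mathbf P_U\xi)$. For $\mathbf G=\boldsymbol\Sigma$ and for $\mathbf G=\boldsymbol\Sigma_i$,*

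$$
\operatorname{range}(\mathbf G-\mathbf I)\subset U,\qquad \operatorname{tr}(\mathbf G-\mathbf I)=-1,\qquad 0\preceq\mathbf G\preceq m\mathbf I.\tag{4}
$$

*(c) If $\mathbf B\in\mathbb R^{r\times D}$ with $1\le r\le m$ satisfies $\mathbf B\boldsymbol\Sigma_i\mathbf B^\top\succeq s^2\mathbf I$ for some $s>0$, then*

$$
\mathbb E_{\nu_i}e^{-|\mathbf B\xi|^2/2}\le(2^{10}m/s)^r .
$$

*Proof.* (a) An accepted draw from $\nu_i$ has density proportional to $e^{-|\mathbf T\xi|^2/2}$ on $K_i$, and $\mathbf T$ has a constant Jacobian on $n_i^\perp$. The cone $\mathbf TK_i$ is invariant under translations by $\mathbf TU^\perp=(\mathbf T^{-\top}U)^\perp$.

(b) The measure $\nu_i$ factorizes over $n_i^\perp=(n_i^\perp\cap U)\oplus U^\perp$. Its first factor is a standard Gaussian measure of dimension $\dim U-1$ conditioned on a cone. Hence $\mathbb E_{\nu_i}|\mathbf P_U\xi|^2=\dim U-1$. This gives (4) for $\boldsymbol\Sigma_i$, and by averaging for $\boldsymbol\Sigma$.

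(c) By (3) for the first factor, and since the second is centred, $\mathbb E_{\nu_i}(b^\top\xi)^2\le2m\operatorname{Var}_{\nu_i}(b^\top\xi)$ for all $b$. Thus $\mathbf B\xi$ is log-concave with covariance at least $s^2\mathbf I/(2m)$. By (F2), its density is at most $(2^8\sqrt{2mr}/s)^r$. Multiplication by $(2\pi)^{r/2}$ gives the bound. ∎

The trace in (4) records that every component lacks one dimension. By (a), this remains exactly true after any filter, however inaccurately the filter was chosen.

**Lemma 2.** *Let $0<\eta\le\frac12$, and let $\hat{\boldsymbol\Sigma}$ be the empirical second-moment matrix of $N$ independent draws from a conic mixture. Let $i_*$ be an index of largest weight. Except with probability $cm^3D/(\eta^2N)$,*

$$
\|\hat{\boldsymbol\Sigma}-\boldsymbol\Sigma\|\le\eta,\qquad
\frac1{4m}\boldsymbol\Sigma_{i_*}\preceq\hat{\boldsymbol\Sigma}\preceq2\sum_{j:\,p_j\ge N^{-2}}\boldsymbol\Sigma_j .\tag{5}
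$$

*Proof.* We may assume $N\ge2mD$. Consider a random vector $(u,g)$, where $\mathbb E|u|^4\le cm^2$ and $g$ is an independent standard Gaussian vector of dimension at most $D$. From $n\ge D$ draws, its second-moment matrix is estimated with mean squared error at most $cm^2D/n$. Indeed, the $uu^\top$ and $ug^\top$ blocks have mean squared Frobenius errors at most $\mathbb E|u|^4/n$ and $D\,\mathbb E|u|^2/n$, and (F4) covers the last block. We use this three times, with $g=\mathbf P_{U^\perp}\xi$ and Markov's inequality.

The choice $u=\mathbf P_U\xi$ gives the first bound in (5).

By Chebyshev's inequality, at least $N/(2m)$ draws come from $\nu_{i_*}$, except with probability $4m/N$. For these draws take $u=\mathbf G^{-1/2}\mathbf P_U\xi$, where $\mathbf G=\boldsymbol\Sigma_{i_*}|_U$ is inverted on its range. The fourth-moment condition follows from (F1). The empirical matrix of these draws is therefore at least $\boldsymbol\Sigma_{i_*}/2$, except with probability $cm^3D/N$. This gives the lower bound.

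Except with probability $m/N$, no draw comes from a component of weight less than $N^{-2}$. Condition on this event, and define $u$ in the same way with $\mathbf G=\sum_{p_j\ge N^{-2}}\boldsymbol\Sigma_j|_U$. Under each remaining component, $\mathbb Euu^\top\preceq\mathbf I$ and hence $\mathbb E|u|^4\le cm^2$. The empirical matrix of $(u,g)$ is thus at most $2\mathbf I$, except with probability $cm^2D/N$. This gives the upper bound. ∎

### 3.2 The iteration

We use the constants

$$
a=2m+1+\lceil8m/\beta\rceil,\qquad \theta_0=e^{-4m^2},\qquad\theta_{j+1}=\theta_j^{13am^2},
$$

$$
\rho_*=\theta_{m+1},\qquad\kappa=10m^2/\rho_*,\qquad\eta=\kappa^{-(m+2)} .
$$

Let $\mathcal R$ be the set of the powers of $q=(1+\frac1{4m})^{-1/2}$ that lie in $[\rho_*,1]$. The batch size is $N=\lceil C_1D\log D\rceil$ with a sufficiently large $C_1=C_1(m,\beta)$. For a subspace $V$ and $0<\rho\le1$ we define the filter

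$$
\mathbf T(V,\rho)=\rho^{-1}\mathbf P_V+\mathbf P_{V^\perp}.
$$

**Algorithm 1: One step of the iteration.** The input is a source of draws from a conic mixture $\nu$. Every estimate uses $N$ fresh draws from the measure in question.

1. **Rescaling.** Compute the empirical second-moment matrix $\hat{\boldsymbol\Sigma}$ of $\nu$. If it is singular, return a nonzero vector of its kernel and stop. Otherwise let $\mathbf T_0$ be obtained by applying $\lambda\mapsto\max\{1,(4\lambda)^{-1/2}\}$ to the eigenvalues of $\hat{\boldsymbol\Sigma}$. Set $\mu=\nu^{\mathbf T_0}$ and $V=\{0\}$.

2. **Basis update.** For each $\rho\in\mathcal R$, compute the empirical second-moment matrix $\hat{\boldsymbol\Sigma}_\rho$ of $\mu^{\mathbf T(V,\rho)}$ and
$$\hat{\mathbf M}_\rho=\mathbf P_{V^\perp}(\hat{\boldsymbol\Sigma}_\rho-\mathbf I)\mathbf P_{V^\perp}.$$
If one of these matrices has an eigenvalue $\le-1/(4m)$, augment $V$ by one corresponding unit eigenvector and repeat this substep.

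3. **Galerkin step.** Let $b$ run through a $\rho_*/m$-net of the unit sphere of $V$, and $\theta$ through $\theta_0,\dots,\theta_m$. Estimate $z_\mu(\mathbf T(\mathbb Rb,\theta^a))$ by an empirical mean. Choose a pair $(b,\theta)$ whose estimate is at least $\theta/10$, and return the filter $\mathbf T=\mathbf T(\mathbb Rb,\theta^a)\,\mathbf T_0$.

The next step starts from $\nu^{\mathbf T}$. When a kernel vector is returned, we multiply it by the transpose of the product of the preceding filters. By Lemma 1(a), this takes normals back to the original coordinates.

As in [5], only the subspace is kept from the basis update. The last substep involves only $\mathbf P_V\xi$. All algorithms are aborted if an instruction cannot be carried out or if the budget stated in the corresponding theorem is exhausted.

### 3.3 Exactness property of the iteration

**Theorem 1 (Exactness property).** *For every conic mixture, the iteration returns a nonzero multiple of one of the normals $n_i$ with probability at least $1-1/(40m)$. It uses at most $CD^{1+\beta}$ draws and $CD^{3+\beta}$ operations. The constant is independent of the weights, the shapes of the cones and the angles between the normals.*

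The proof rests on two lemmas about a single step. We call a matrix estimate *accurate* if it satisfies (5), and an estimate in substep 3 accurate if its error is at most $\eta$. The first lemma shows that $\mu$, projected onto $V$, has more mass near the origin than a measure with a moderate density could have.

**Lemma 3.** *If the estimates are accurate, the basis update ends with a subspace of dimension $r$, where $1\le r\le m$, such that*

$$
z_\mu(\mathbf T(V,\rho))\ge\rho^{\,r-1/4}\qquad(\rho_*\le\rho\le1).\tag{6}
$$

*Every filter used in the basis update has acceptance probability at least $\rho_*^{m^2}$ under $\mu$.*

*Proof.* Let $U$ be the subspace of $\mu$, and let $\boldsymbol\Sigma_\rho$ and $\mathbf M_\rho$ be the exact counterparts of the estimated matrices.

We first bound the dimension. Put $\delta=\|\mathbf P_{U^\perp}\mathbf P_V\|$, and let $e\perp V$ be the vector about to be added. By Lemma 1, $(\boldsymbol\Sigma_\rho-\mathbf I)e$ has length at most $m$ and equals $\mathbf T(V,\rho)^{-1}u$ for some $u\in U$. Hence $|u|\le m/\rho_*$ and $\mathbf M_\rho e=u-\mathbf P_Vu$. The eigenvalue equation for $e$ then gives

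$$
|\mathbf P_{U^\perp}e|\le4m\big(|\mathbf P_{U^\perp}\mathbf M_\rho e|+\eta\big)\le4m\,(m\delta/\rho_*+\eta).
$$

The new value of $\delta$ is at most $\delta+|\mathbf P_{U^\perp}e|\le\kappa(\delta+\eta)/2$. After $j$ augmentations we therefore have $\delta\le\kappa^j\eta$. For $j=m+1$ this would be less than $1$, so that $\mathbf P_U$ would be injective on a space of dimension $m+1$. Thus $\dim V\le m$ throughout.

For any of these subspaces, of dimension $r$, put $z(\rho)=z_\mu(\mathbf T(V,\rho))$ and $g(\rho)=\operatorname{tr}(\mathbf P_V\boldsymbol\Sigma_\rho)$. Differentiating $z(\rho)=\mathbb E_\mu\exp(-\frac12(\rho^{-2}-1)|\mathbf P_V\xi|^2)$ and using the trace in (4), we obtain

$$
\frac{\rho z'(\rho)}{z(\rho)}=g(\rho),\qquad \operatorname{tr}\mathbf M_\rho=r-1-g(\rho).\tag{7}
$$

Since $g\le rm\le m^2$ and $z(1)=1$, it follows that $z(\rho)\ge\rho^{m^2}$.

At termination, $\mathbf M_\rho\succeq-\mathbf I/(2m)$ for all $\rho\in\mathcal R$. These matrices have rank at most $m$, so their traces are at least $-\frac12$. By (7), $g\le r-\frac12$ on $\mathcal R$. In particular $r\ge1$.

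The quantity $\rho^2g(\rho)$ is the mean of $|\mathbf P_V\xi|^2$ under $\mu$ reweighted by $\exp(-\frac12(\rho^{-2}-1)|\mathbf P_V\xi|^2)$. It is nondecreasing in $\rho$, because its derivative is $\rho^{-3}$ times a variance. Every $\rho\in[\rho_*,1]$ lies in $[q\rho',\rho']$ for some $\rho'\in\mathcal R$, and so

$$
g(\rho)\le q^{-2}g(\rho')\le\big(1+\tfrac1{4m}\big)\big(r-\tfrac12\big)\le r-\tfrac14 .
$$

Integrating the first identity in (7) yields (6). ∎

The second lemma shows that one component is suppressed much more strongly than the mixture as a whole.

**Lemma 4 (Progress in one step).** *Suppose that the estimates are accurate. Then Algorithm 1 either returns a nonzero multiple of a normal of $\nu$, or it returns a filter $\mathbf T$ such that, for the chosen $\theta$,*

$$
z_\nu(\mathbf T)\ge\theta^2,\qquad z_{\nu_j}(\mathbf T)\le\theta^{a-1}\quad\text{for some $j$ with $p_j\ge N^{-2}$}.\tag{8}
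$$

*Proof.* By the lower bound in (5), a kernel vector of $\hat{\boldsymbol\Sigma}$ lies in the kernel of $\boldsymbol\Sigma_{i_*}$, which is $\mathbb Rn_{i_*}$. Suppose from now on that $\hat{\boldsymbol\Sigma}$ is invertible.

*(i) The rescaling.* By (4) and (5), at most $m$ eigenvalues of $\hat{\boldsymbol\Sigma}$ are less than $\frac14$. Hence $\mathbf Q=\mathbf T_0^2-\mathbf I\succeq0$ satisfies $\operatorname{tr}(\mathbf Q\hat{\boldsymbol\Sigma})\le m/4$, and (5) gives $\operatorname{tr}(\mathbf Q\boldsymbol\Sigma_{i_*})\le m^2$. Jensen's inequality on this component shows that

$$
z_\nu(\mathbf T_0)\ge m^{-1}e^{-m^2/2}.\tag{9}
$$

*(ii) The Galerkin step finds a pair.* Write $\mu=\sum_i\tilde p_i\mu_i$ and $|b|_i^2=\mathbb E_{\mu_i}(b^\top\xi)^2$. One of the $m+1$ intervals $(\theta_{k+1},\theta_k]$, $0\le k\le m$, contains no weight $\tilde p_i$. Put $\theta=\theta_k$. We claim that

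$$
\tilde p_i>\theta\quad\text{and}\quad|b|_i<\theta^a\qquad\text{for some $i$ and some unit vector $b\in V$.}\tag{10}
$$

Assume the contrary, and take $\rho=\theta^{12am}\in[\rho_*,\frac12]$. Let the columns of $\mathbf V$ be an orthonormal basis of $V$. To each component with $\tilde p_i>\theta$ we apply Lemma 1(c), with $\mathbf B=(\rho^{-2}-1)^{1/2}\mathbf V^\top$ and $s=\theta^a/(2\rho)$. Its acceptance probability under $\mathbf T(V,\rho)$ is at most

$$
(2^{11}m\rho\,\theta^{-a})^r\le\rho^r\theta^{-2am}.
$$

The other components have total weight at most $m\theta^{13am^2}\le\rho^m\le\rho^r$. Dividing (6) by $\rho^r$ now gives $\theta^{-3am}\le\theta^{-2am}+1$, which is false. This proves (10).

By (4), a nearest point $b'$ of the net satisfies $|b'|_i\le\theta^a+\rho_*\le2\theta^a$. Jensen's inequality gives $z_\mu(\mathbf T(\mathbb Rb',\theta^a))\ge e^{-2}\theta$. Since $\eta\le\theta/30$, the pair $(b',\theta)$ passes the test.

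*(iii) Every chosen pair makes progress.* Let $(b,\theta)$ now be any pair that passes the test. Its acceptance probability under $\mu$ is at least $\theta/15$. With (9) and $\theta\le\theta_0$, this gives $z_\nu(\mathbf T)\ge\theta^2$.

Put $v=\mathbf T_0b$. Since $\mathbf T_0\hat{\boldsymbol\Sigma}\mathbf T_0\succeq\mathbf I/4$, we have $v^\top\hat{\boldsymbol\Sigma}v\ge\frac14$. By the upper bound in (5), there is a $j$ with $p_j\ge N^{-2}$ and $v^\top\boldsymbol\Sigma_jv\ge1/(8m)$. Moreover,

$$
w_{\mathbf T}(\xi)\le\exp\big(-\tfrac12(\theta^{-2a}-1)(v^\top\xi)^2\big).
$$

Lemma 1(c) with $r=1$ yields $z_{\nu_j}(\mathbf T)\le2^{11}m\sqrt{8m}\;\theta^a\le\theta^{a-1}$. ∎

It remains to pass from one step to the whole iteration.

*Proof of Theorem 1.* Put $\omega=\rho_*N^{-2}$. For the current weights, define

$$
\Phi=\sum_i\max\{0,\log(p_i/\omega)\},\qquad 0\le\Phi\le m\log(1/\omega).
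$$

Consider a step with accurate estimates that returns a filter. By (8) and Lemma 1(a), every weight grows at most by the factor $\theta^{-2}$, while $p_j$ is multiplied by at most $\theta^{a-3}$. Since $p_j\theta^{a-3}\ge\omega$, the $j$th term of $\Phi$ drops by at least $(a-3)\log(1/\theta)$. Altogether $\Phi$ decreases by at least

$$
(a-2m-1)\log(1/\theta)\ge(8m/\beta)\log(1/\theta).
$$

As long as all estimates are accurate, the chosen values of $\theta$ therefore satisfy

$$
\sum_{\text{steps}}\log(1/\theta)\le\tfrac\beta8\log(1/\omega).
$$

Hence there are at most $C\log N$ steps, and by Lemma 4 the last one returns a normal. Furthermore, the product of the returned filters always has acceptance probability at least

$$
\prod_{\text{steps}}\theta^2\ge\omega^{\beta/4}\ge\rho_*N^{-\beta/2}.\tag{11}
$$

Up to the first inaccurate estimate, at most $C\log N$ estimates are made. Conditionally on the past, each is inaccurate with probability at most $CD/N$, by Lemma 2 or Chebyshev's inequality. These constants do not depend on $C_1$. For large $C_1$, all estimates are thus accurate except with probability $1/(80m)$.

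By (9), (11) and Lemma 3, a batch begun before any inaccurate estimate needs on average at most $CN^{1+\beta/2}$ draws from the original mixture. The expected total for these batches is at most $CN^{1+\beta/2}\log N\le CD^{1+\beta}$. By Markov's inequality, $80m$ times this bound is exceeded with probability at most $1/(80m)$. Each draw costs $O(D^2)$ operations, and each estimate a further $O(D^3)$. ∎

## 4 ReLU networks: a learning algorithm with an exactness property and a robust error bound

Let $\mathcal F_m$ be the class of continuous functions $f:\mathbb R^d\to\mathbb R$ of the following form. There is a subspace $U_0$ with $\dim U_0\le m-1$. There are at most $m$ disjoint, nonempty, open convex cones $\Omega_i=\Omega_i+U_0^\perp$ whose closures cover $\mathbb R^d$, and

$$
f(x)=\ell_i^\top x\quad\text{on }\Omega_i,\qquad\ell_i\in U_0 .
$$

We call the vectors $\ell_i$ the *slopes* of $f$. The Lipschitz constant of $f$ is $\Lambda=\max_i|\ell_i|$.

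A network without biases and with $S\ge1$ units belongs to $\mathcal F_m$ for $m=2^S$, whatever its depth. Indeed, let $U_0$ be the span of the weight vectors of the first layer. By induction over the layers, the inputs with a given pattern of active units form a convex cone on which $f$ is linear. The nonempty interiors of these cones are the $\Omega_i$.

### 4.1 The learning algorithm

Let $\mathcal L\subset\mathbb R^d$ be a finite set. A sample $(x,y)$ with $y=f(x)$ is *unexplained* if $y\ne\ell^\top x$ for all $\ell\in\mathcal L$. The *cells* of $\mathcal L$ are the nonempty open convex cones on which the values $\ell^\top x$, $\ell\in\mathcal L$, have a fixed strict order. We write $\mathbb P$ for the standard Gaussian measure, and set $n_0=\lceil c\,m^2m!\rceil$ with a sufficiently large $c$.

**Algorithm 2: Learning $f\in\mathcal F_m$ with tolerance $\gamma\in(0,1)$.**

1. **Basis.** Start with $\mathcal L=\emptyset$ and repeat the following.

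   (a) Draw $n=\lceil400m/\gamma\rceil$ samples. If fewer than $\gamma n/2$ are unexplained, go to substep 2.

   (b) Let $t=1+\max|y|$, taken over $100m$ further unexplained samples. Let $\nu$ be the law of $(x,y/t)$ when unexplained samples are accepted with probability $e^{-y^2/(2t^2)}$ and all others are rejected.

   (c) Apply the iteration of Section 3 to $\nu$. Scale its output to the form $(\ell,-t)$ and add $\ell$ to $\mathcal L$.

2. **Galerkin step.** Let $W=\operatorname{span}\mathcal L$ and draw $\lceil2n_0/\gamma\rceil$ samples. On each cell that receives at least $n_0$ of them, let $\hat f$ be a least-squares fit to the first $n_0$ by a function $v^\top x$ with $v\in W$. Elsewhere set $\hat f=0$.

The algorithm does not need to know $\Lambda$.

### 4.2 Exactness property of the learning algorithm

**Theorem 2 (Exactness property).** *Let $f\in\mathcal F_m$. The first substep of Algorithm 2 uses at most $Cd^{1+\beta}/\gamma$ samples and $Cd^{3+\beta}/\gamma$ operations. With probability at least $0.9$, every element of $\mathcal L$ is exactly a slope of $f$, and*

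$$
\mathbb P\big(f(x)\ne\ell^\top x\text{ for all }\ell\in\mathcal L\big)\le\gamma.\tag{12}
$$

*In particular, $\mathcal L$ then contains every slope that $f$ has on a set of probability greater than $\gamma$.*

*Proof.* Suppose that the current list consists of slopes, and let $\pi$ be the probability in (12). Up to a null set, the unexplained samples are those with $x\in\Omega_i$ for some $i$ with $\ell_i\notin\mathcal L$.

Call the test (a) wrong if it ends the loop although $\pi>\gamma$, or continues although $\pi<\gamma/4$. By Chebyshev's inequality, this has probability at most $4/(\gamma n)\le1/(100m)$. Except with probability $2^{-100m}$, the number $t$ is at least a median of $|y|$ for unexplained samples. If neither failure occurs, a sample yields a draw from $\nu$ with probability at least $\pi e^{-1/2}/2\ge\gamma/16$.

On $\Omega_i$ with $\ell_i\notin\mathcal L$, an accepted $x$ has density proportional to $\exp(-\frac12|(x,y/t)|^2)$. Hence $\nu$ is a conic mixture, with

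$$
U=U_0\times\mathbb R,\qquad K_i=\{(x,\ell_i^\top x/t):x\in\Omega_i\},
$$

and with normals parallel to $(\ell_i,-t)$. By Theorem 1, part (c) adds a new slope, except with probability $1/(40m)$.

Before the first failure there are at most $m$ rounds and $m+1$ tests. The failures considered so far thus have total probability less than $0.05$. The expected number of samples used before a failure is at most $Cd^{1+\beta}/\gamma$, and twenty times this bound is exceeded with probability at most $0.05$. The operation count follows from Theorem 1, since testing a sample costs $O(md)$. ∎

### 4.3 Robustness to small singular values

**Theorem 3 (Robust error bound).** *Let $f\in\mathcal F_m$ and $0<\varepsilon\le1$, and set $\gamma=\varepsilon^2/(1000m^2+m\cdot m!)$. Algorithm 2 uses at most $Cd^{1+\beta}\varepsilon^{-2}$ samples and $Cd^{3+\beta}\varepsilon^{-2}$ operations, and with probability at least $0.8$,*

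$$
\|\hat f-f\|_{L^2(\mathbb P)}\le\varepsilon\Lambda .
$$

*The constant depends only on $m$ and $\beta$. For a ReLU network without biases, it thus depends only on $S$ and $\beta$, and not on the norms or singular values of the weight matrices.*

**Remark.** This establishes (1). The exponent of $d$ in the sample bound cannot be less than $1$, since already linear functions need a number of samples proportional to $d$. The choices in Section 3.2 give $C\le\exp((m/\beta)^{cm})$. The gain over [7, 11, 12] therefore lies in the joint dependence on $d$ and $\varepsilon$, and not in the dependence on $S$.

For the proof we first show that the trial space of the Galerkin step contains a good approximation. This is the localized form of (2).

**Lemma 5.** *Let $\mathcal L$ be a set of slopes that satisfies (12). For each cell $Z$ there is a vector $v_Z\in W$ such that*

$$
\sum_Z\int_Z(f-v_Z^\top x)^2\,d\mathbb P\le12m^2\Lambda^2\gamma .
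$$

*Proof.* The list is nonempty because $\gamma<1$. Fix a cell $Z$, and number the elements of $\mathcal L$ so that $\ell_1^\top x<\dots<\ell_k^\top x$ on $Z$, where $k\le m$. For $1\le j<k$ put

$$
\Delta_j=(\ell_{j+1}-\ell_j)^\top x,\qquad g_j=\min\{(f-\ell_j^\top x)_+,\Delta_j\},
$$

and let $g_0=(\ell_1^\top x-f)_+$ and $g_k=(f-\ell_k^\top x)_+$. On $Z$ we then have

$$
f=\ell_1^\top x-g_0+g_1+\dots+g_k .
$$

For $1\le j<k$, let $B_j$ be the subset of $Z$ where $\ell_j^\top x<f<\ell_{j+1}^\top x$. Let $B_0$ and $B_k$ be the subsets where $g_0>0$ and $g_k>0$. These sets are disjoint and consist of unexplained points.

For $1\le j<k$, the function $h_j=g_j/\Delta_j$ is locally Lipschitz on $Z$ with values in $[0,1]$. Its gradient vanishes almost everywhere outside $B_j$, and almost everywhere on $B_j$,

$$
|\Delta_j\nabla h_j|=|\nabla f-(1-h_j)\ell_j-h_j\ell_{j+1}|\le2\Lambda .
$$

Since $\Delta_j$ is linear and positive on $Z$, its square is log-concave. We apply (F3) to $h_j$ and the probability measure proportional to $\Delta_j^2\,d\mathbb P$ on $Z$. With $\bar h_j$ the mean of $h_j$ under this measure, we obtain

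$$
\int_Z(g_j-\bar h_j\Delta_j)^2\,d\mathbb P\le\int_Z|\nabla h_j|^2\Delta_j^2\,d\mathbb P\le4\Lambda^2\,\mathbb P(B_j).
$$

For $j=0$ and $j=k$, the function $g_j$ is positively homogeneous and depends only on $\mathbf P_{U_0}x$. Its gradient is bounded by $2\Lambda$ and vanishes almost everywhere outside $B_j$. As $Z$ is a cone invariant under $U_0^\perp$, inequality (3) and (F3) for the Gaussian measure conditioned on $Z$ give

$$
\int_Zg_j^2\,d\mathbb P\le8m\Lambda^2\,\mathbb P(B_j).
$$

Set $v_Z=\ell_1+\sum_{j=1}^{k-1}\bar h_j(\ell_{j+1}-\ell_j)$. By the Cauchy–Schwarz inequality,

$$
\int_Z(f-v_Z^\top x)^2\,d\mathbb P\le8m(m+1)\Lambda^2\sum_{j=0}^k\mathbb P(B_j).
$$

Summing over the cells and using (12) proves the lemma. ∎

It remains to compare the Galerkin approximation with this function.

*Proof of Theorem 3.* The cost follows from Theorem 2. Condition on a list $\mathcal L$ with the properties stated there. It has at most $m!$ cells. Let $\|\cdot\|_Z$ be the $L^2$ norm of the Gaussian measure conditioned on $Z$. On a cell where a fit is made, let $\|\cdot\|_{Z,n_0}$ be the empirical norm of the $n_0$ points used.

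By Chebyshev's inequality, a cell of probability at least $\gamma$ receives $n_0$ samples, except with probability $2/n_0$. Given the cells into which the samples fall, the points in $Z$ are independent and log-concave. By (F1), the empirical Gram matrix of a $\|\cdot\|_Z$-orthonormal basis of $\{v^\top x:v\in W\}$ has mean squared Frobenius distance at most $cm^2/n_0$ from $\mathbf I$. By the choice of $n_0$, the following therefore holds except with probability $0.05$: a fit is made on every cell of probability at least $\gamma$, and on every fitted cell

$$
\|v^\top x\|_Z^2\le2\|v^\top x\|_{Z,n_0}^2\qquad(v\in W).
$$

Let $e_Z=f-v_Z^\top x$, with $v_Z$ from Lemma 5. On a fitted cell, $\hat f-v_Z^\top x$ is the empirical orthogonal projection of $e_Z$. Consequently,

$$
\|\hat f-f\|_Z^2\le2\|e_Z\|_Z^2+4\|e_Z\|_{Z,n_0}^2 .
$$

The mean of $\|e_Z\|_{Z,n_0}^2$ is $\|e_Z\|_Z^2$. We multiply by $\mathbb P(Z)$, sum over the fitted cells, and apply Markov's inequality and Lemma 5. Except with a further probability $0.05$, these cells contribute at most

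$$
(2+80)\cdot12m^2\Lambda^2\gamma\le1000m^2\Lambda^2\gamma
$$

to the squared error.

On any other cell, $\hat f=0$ and $\mathbb P(Z)<\gamma$. We have $|f|\le\Lambda|\mathbf P_{U_0}x|$, and the mean of $|\mathbf P_{U_0}x|^2$ on the cone $Z$ is $\dim U_0$. These cells thus contribute at most $m\cdot m!\,\Lambda^2\gamma$. By the choice of $\gamma$, the squared error is at most $\varepsilon^2\Lambda^2$. ∎
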